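\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BG}{\mathbb{G}}
\newcommand{\BH}{\mathbb{H}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BV}{\mathbb{V}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\FM}{\mathfrak{M}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\Jbar}{\overline{J}}
\newcommand{\QJ}{\mathrm{QJ}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\ev}{\mathrm{ev}}
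\newcommand{\tor}{\mathrm{tor}}
\newcommand{\sfm}{\mathsf{m}}
\newcommand{\sfc}{\mathsf{c}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sI}{\mathsf{I}}
\newcommand{\sO}{\mathsf{O}}
\newcommand{\bfm}{\mathbf{m}}
\newcommand{\bfj}{\mathbf{j}}
\newcommand{\bfx}{\mathbf{x}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}
\title[Quantum cohomology of the universal compactified Jacobian]{The quantum cohomology of the universal compactified Jacobian and the intrinsic cohomology ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that all genus $0$ primary Gromov--Witten series in fiber classes of a universal fine compactified Jacobian over $\Mbar_{g,n}$, $n\geq1$, with at least three insertions, are quasi-Jacobi forms. The forms do not depend on the stability condition, which only selects a domain of Fourier expansion. Their weights are given by a canonical splitting of the perverse filtration.

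It follows that the cohomology rings of all these compactified Jacobians, which are in general not isomorphic, are specializations of one graded algebra over the ring of quasi-Jacobi forms. The intrinsic cohomology ring of Bae--Maulik--Shen--Yin is the specialization at the cuspidal cubic.

The proof combines Fay identities in the quantum cohomology of periodic toric varieties with a local-to-global principle for rational curves in degenerating Jacobians.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{Overview}
All spaces in this paper are complex, cohomology has rational coefficients, and $g,n\geq 1$.

The universal Jacobian has infinitely many fine compactifications over $\Mbar_{g,n}$, one for each chamber in a space of stability conditions. Bae, Maulik, Shen, and Yin proved two contrasting results about them \cite[Theorems 0.5 and 0.6]{BMSY}. The cohomology ring depends on the chamber, but its associated graded for the perverse filtration does not. They named the latter the \emph{intrinsic cohomology ring} and asked for its geometric meaning.

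We show that both results are explained by the rational curves in the singular fibers. Once the cup-product is corrected by these curves, the dependence on the chamber disappears and the structure constants become quasi-Jacobi forms. The outcome is a single family of rings, parameterized by an auxiliary elliptic curve with a configuration of points on it. When this curve degenerates to a nodal cubic, the family has one limit for each chamber, and these limits are the cohomology rings of the compactified Jacobians. At the cuspidal cubic we find the intrinsic ring. The perverse grading is matched with the weight of modular forms.

\subsection{Fine compactified Jacobians}
Let $\BV$ be the lattice of line bundles of relative degree $0$ on the universal curve over $\Mbar_{g,n}$, modulo pullbacks from the base. Suppose that $Z$ is a proper subcurve of a stable curve, and that $Z$ and its complement are connected. We call the linear form $\deg_Z$ on $\BV$ a \emph{root}. There are finitely many roots. An element $\phi\in\BV_\BR$ is \emph{nondegenerate} if no root takes an integral value on it. In this case we have the fine compactified Jacobian
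\[
\pi:\Jbar^\phi_{g,n}\to\Mbar_{g,n}.
\]
It parameterizes rank $1$ torsion-free sheaves $\CF$ with $\chi(\CF)=0$ and $\chi(\CF_Z)>\deg_Z\phi$ for every proper subcurve $Z$, where $\CF_Z$ is the torsion-free quotient of $\CF|_Z$. It is a nonsingular proper Deligne--Mumford stack. After a twist by the first marking $p_1$, every universal fine compactified Jacobian of Kass--Pagani \cite{KP}, of any degree, has this form.

Let $p$ be the universal curve over $\Jbar^\phi_{g,n}$. We use the divisor classes
\[
\Theta:=-c_1(Rp_*\CF),\qquad \xi_N:=c_1(Rp_*(\CF\otimes N))-c_1(Rp_*\CF),\quad N\in\BV.
\]
The class $\beta$ of a curve in a fiber of $\pi$ is recorded by the integer $\Theta\cdot\beta$ and the linear form $N\mapsto\xi_N\cdot\beta$. With $z\in\BV_\BC$ and $\kappa:=\omega(-(2g-2)p_1)\in\BV$, put
\[
Q^\beta:=(-1)^{\xi_\kappa\cdot\beta}\,q^{\Theta\cdot\beta}e^{-\xi_z\cdot\beta}.
\]
We call $(\Theta+\xi_\phi)\cdot\beta$ the \emph{order} of this monomial; it is positive for nonconstant curves. Let $M_\beta$ be the moduli space of genus $0$ stable maps of class $\beta$ to the fibers of $\pi$, with markings $0,\dots,r$. For $r\geq2$ define
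\begin{equation}\label{eq:GW}
m^\phi_r(a_1,\dots,a_r):=\sum_\beta Q^\beta\,\ev_{0*}\Big(\prod_{i=1}^r\ev_i^*a_i\cap[M_\beta]^{\mathrm{vir}}\Big),\qquad a_i\in H^*(\Jbar^\phi_{g,n}).
\end{equation}
Thus $m_2^\phi$ is the small quantum product relative to $\Mbar_{g,n}$, and the $m_r^\phi$ together form the big quantum product.

\subsection{Quasi-Jacobi forms}\label{sec:QJ}
Let $\vartheta(\zeta)$ be the odd Jacobi theta function of the lattice $2\pi i(\BZ+\tau\BZ)$, and let $q=e^{2\pi i\tau}$. The Kronecker function is
\[
F(x,\zeta):=\frac{\vartheta'(0)\vartheta(x+\zeta)}{\vartheta(x)\vartheta(\zeta)}=\sum_{k\geq0}F_k(\zeta)x^{k-1}.
\]
For an integer $m_0$ and $|q|^{m_0+1}<|e^{-\zeta}|<|q|^{m_0}$, it has the expansion
\begin{equation}\label{eq:Kron}
F(x,\zeta)=\frac{e^{m_0x}}{1-e^{-x}}+\sum_{m>m_0}\frac{e^{mx}\,e^\zeta q^m}{e^\zeta q^m-1}+\sum_{m\leq m_0}\frac{e^{mx}}{e^\zeta q^m-1};
\end{equation}
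see \cite{Zag}. For even $k$ let $G_k=-\frac{B_k}{2k}+\sum_{d,l\geq1}d^{k-1}q^{dl}$ be the Eisenstein series.

We define $\QJ$ to be the $\BQ$-algebra of functions of $(z,\tau)$ generated by the $G_k$, of weight $k$, and by the derivatives $F_k^{(l)}(\alpha(z))$, of weight $k+l$, where $\alpha$ runs over the roots. Its elements are meromorphic quasi-Jacobi forms of index $0$. Under $(z,\tau)\mapsto(z/(\tau+d),-1/(\tau+d))$, with $d\in\BZ$, an element $f$ of weight $w$ becomes $(\tau+d)^w(f+O(1/d))$. Hence the weight is a grading:
\[
\QJ=\bigoplus_{w\geq0}\QJ_w,\qquad\QJ_0=\BQ.
\]
The \emph{$\phi$-expansion} of an element of $\QJ$ is its Fourier expansion in the domain where $-\mathrm{Re}(z)/\log|q|$ lies in the chamber of $\phi$. It is computed by \eqref{eq:Kron} with $m_0=\lfloor\alpha(\phi)\rfloor$. All its nonconstant terms have positive order, so the constant term is a ring homomorphism $c_\phi:\QJ\to\BQ$. In terms of Bernoulli polynomials,
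\begin{equation}\label{eq:const}
c_\phi(G_k)=-\frac{B_k}{2k},\qquad c_\phi\big(F_k(\alpha(z))\big)=\frac{B_k(\lceil\alpha(\phi)\rceil)}{k!},
\end{equation}
and $c_\phi$ kills the derivatives of the $F_k$.

\subsection{Main results}

\begin{thm}\label{thm:main}
There are graded $H^*(\Mbar_{g,n})$-modules $\BH_0,\dots,\BH_{2g}$, with direct sum $\BH$, and $H^*(\Mbar_{g,n})$-multilinear maps
\[
\sfm_r:\BH^{\otimes r}\to\BH\otimes\QJ,\qquad r\geq2,
\]
which depend only on $g$ and $n$. For each nondegenerate $\phi$ there is a canonical isomorphism of modules $\BH\simeq H^*(\Jbar^\phi_{g,n})$, under which the following hold.
\begin{enumerate}
\item[(i)] (Splitting) The perverse filtration of $\pi$ is $P_k=\BH_0\oplus\cdots\oplus\BH_k$.
\item[(ii)] (Modularity) The series $m^\phi_r$ is the $\phi$-expansion of $\sfm_r$.
\item[(iii)] (Weight and perversity) We have
\[
\sfm_r(\BH_{k_1},\dots,\BH_{k_r})\subset\bigoplus_k\BH_k\otimes\QJ_{k_1+\cdots+k_r-k}.
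\]
\end{enumerate}
\end{thm}

The insertions in Theorem \ref{thm:main} are arbitrary. They need not be tautological, algebraic, or of even degree. The case $r=2$ gives the family of rings described above.

\begin{cor}\label{cor:ring}
The product $\sfm_2$ makes $\BH\otimes\QJ$ a bigraded algebra over $H^*(\Mbar_{g,n})\otimes\QJ$ with the following specializations.
\begin{enumerate}
\item[(i)] Its base change along $c_\phi$ is the cohomology ring $H^*(\Jbar^\phi_{g,n})$.
\item[(ii)] Its base change along $\QJ\to\QJ/\QJ_{>0}$ is the intrinsic cohomology ring $\Gr^PH^*(\Jbar^\phi_{g,n})$.
\end{enumerate}
\end{cor}

In (ii) all forms of positive weight are set to zero. This is the limit in which the periods and $z$ are scaled to infinity, so that the elliptic curve becomes a cuspidal cubic. The multiplicativity of the perverse filtration and the independence of $\Gr^P$ from $\phi$ come out of the proof, which uses no Fourier transform.

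Together with \eqref{eq:const}, the theorem also describes how the ordinary cup-product varies with the stability condition.

\begin{cor}\label{cor:poly}
The component $\BH_k\otimes\BH_l\to\BH_{k+l-w}$ of the cup-product of $\Jbar^\phi_{g,n}$ is a polynomial of degree at most $w$ in the integers $\lceil\alpha(\phi)\rceil$, with coefficients independent of $\phi$.
\end{cor}

As an illustration, take $(g,n)=(1,2)$, and let $\xi$ be the component in $\BH_1$ of $\xi_{\CO(p_2-p_1)}$. Curves meeting $\xi$ nontrivially lie over the point of $\Mbar_{1,2}$ with two nonseparating nodes, which has two automorphisms. Let $\alpha$ be the degree on the component containing $p_2$. Each chain of odd length in the universal cover of this fiber counts as one $(-1,-1)$-curve, and the three-point function of $\xi$ is $\frac12\frac{\vartheta'}{\vartheta}(\alpha(z))$. Its constant terms are the intersection numbers $\int\xi^3=\frac12(\lceil\alpha(\phi)\rceil-\frac12)$, while $\xi^3=0$ in the intrinsic ring.

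\subsection{Ideas of the proofs}
The ring $H^*(\Jbar^\phi_{g,n})$ is not generated by divisors, so the usual reconstruction from two-point invariants is not available. Generation by divisors does hold on local covering spaces.

Near a curve with dual graph $\Gamma$, the universal cover of $\Jbar^\phi_{g,n}$ is modeled on a toric variety $Y_\Gamma$ with a periodic fan. Each edge $e$ contributes an infinite chain of divisors, which we collect into a series $D_e(x)$. In Section \ref{sec:local} we sum the toric quantum relations. We find that $D_e(x)$ satisfies the Fay identities of the Kronecker function, with $z$ entering through the cuts of $\Gamma$. These identities are homogeneous and do not involve $\phi$. This proves the theorem equivariantly for each $Y_\Gamma$.

A global operation is in general not determined by its restrictions to an open cover. The Gromov--Witten operations, however, come from the Artin fan, so they commute coherently with the local torus actions. In Section \ref{sec:global} we show that an operation with this property is determined by its effect on the equivariant cohomology of the $Y_\Gamma$.

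Finally, the local weight gradings are compatible with the map $\CL\mapsto\CL^3\otimes\omega^{-1}$. They glue to a global operator, whose eigenspaces are the $\BH_k$.

\subsection{Relations to other work and further discussions}

\subsubsection{Modularity}
Oberdieck and Pixton \cite{OP} conjectured that the Gromov--Witten series of elliptic fibrations are quasi-Jacobi forms. Oberdieck raised the corresponding question for fiber classes of Lagrangian fibrations \cite[Section 1.9]{Ob1} and formulated conjectures for smooth families of abelian varieties \cite{Ob2}. Theorem \ref{thm:main} is a result of this type in genus $0$, for fibers of every dimension and toric rank. We do not prove a holomorphic anomaly equation, and we do not treat source curves of positive genus or the case $n=0$.

\subsubsection{Wall-crossing}
By Theorem \ref{thm:main}(ii), the series \eqref{eq:GW} for different $\phi$ are analytic continuations of each other, as Ruan's crepant transformation conjecture predicts. For ordinary flops such a continuation is due to Lee--Lin--Wang and Lee--Lin--Qu--Wang \cite{LLW,LLQW}. Their results are not used here.

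\subsubsection{Splittings}
For abelian schemes, multiplication by an integer gives a multiplicative splitting of the Leray filtration \cite{DM}. For compactified Jacobians the perverse filtration is multiplicative \cite{MSY,BMSY}. It has a multiplicative splitting in many Lagrangian cases \cite{MSY2}, but not in general \cite{BMSY0}. Theorem \ref{thm:main}(iii) provides a splitting which is multiplicative for the quantum product, once the coefficients are given their modular weights. The rational multiplication map is studied in toric rank one in \cite{BFIM}. Our operator is constructed differently along the boundary.

\subsubsection{The local calculation}
Quotients of products of Tate curves attached to graphs go back to Hausel and Proudfoot; see \cite{DMS}. The relations of Lemma \ref{lem:circuit} are periodic versions of those of McBreen--Shenfeld \cite{MS}. The degree bound in Lemma \ref{lem:window} follows the pattern of windows \cite{HL} and stable envelopes \cite{MO}. Pulling back virtual classes from an Artin fan is an idea of Abramovich--Wise \cite{AW}.

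\section{Toric models}\label{sec:models}

This section recalls the local structure of $\pi$ in coordinates suited to our calculation. We write $B=\Mbar_{g,n}$ and $X=\Jbar^\phi_{g,n}$.

Our toric varieties are nonsingular and locally of finite type. In each degree, their equivariant cohomology consists of the possibly infinite linear combinations of those monomials in the toric divisors which are supported on a cone.

\subsection{The infinite chain}
Let $\CT$ be the toric surface with rays $(1,j)$, $j\in\frac12+\BZ$, in the lattice which they generate, and with a cone between any two consecutive rays. Its toric divisors $L_j\simeq\BP^1$ form the zero fiber of a function $t:\CT\to\BA^1$. For $m\in\BZ$, the fixed point $m$ is $L_{m-1/2}\cap L_{m+1/2}$. Its chart has coordinates $s^\pm_m$, vanishing on $L_{m\pm1/2}$, with $s_m^+s_m^-=t$ and $s^+_{m+1}s^-_m=1$.

Put $\varsigma(x)=e^{x/2}-e^{-x/2}$ and $\sfc(x)=\frac12\coth\frac x2$. We define equivariant divisor classes by
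\[
\rho^+_m:=\sum_{j>m}L_j,\qquad\rho^-_m:=\sum_{j<m}L_j,\qquad D(x)=\sum_{k\geq0}D_kx^{k-1}:=\sum_j\frac{e^{jx}}{\varsigma(x)}L_j.
\]
The classes $\hbar:=D_0=\rho_m^++\rho_m^-$ and $u:=D_1$ are the two equivariant parameters. A direct calculation gives
\begin{equation}\label{eq:restrict}
D(x)|_m=e^{mx}\big(u-m\hbar+\sfc(x)\hbar\big),\qquad\int_{L_j}D(x)=\varsigma(x)e^{jx}.
\end{equation}

Let $A$ be the space of equivariant classes whose integral over $L_j$ is a polynomial in $j$. The integral of $D_k$ has degree $k-2$, and a class with all integrals zero lies in $\BQ[\hbar,u]$. Hence $A$ is a free $\BQ[\hbar,u]$-module with basis $1,D_2,D_3,\dots$. We grade this module by the \emph{weight}
\[
\mathrm{wt}(\hbar)=0,\qquad\mathrm{wt}(u)=1,\qquad\mathrm{wt}(D_k)=k.
\]
The cup-product does not respect this grading. The reflection $L_j\mapsto L_{-j}$ sends $D_k$ to $(-1)^kD_k$. The shift $L_j\mapsto L_{j-1}$ multiplies $D(x)$ by $e^x$, so it acts on $A$ as the exponential of an operator of weight $-1$.

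\subsection{Graphs}\label{sec:graphs}
Let $\Gamma$ be a stable graph with vertices $V$ and oriented edges $E$, and let $\partial:\BR^E\to\BR^V$ be the boundary map. We identify $\phi$ with its multidegree in $\BR^V$. The torus $K=\BG_m^V/\BG_m$ acts on $\CT^E$. On the factor of an edge from $v$ to $v'$, an element $\lambda$ multiplies $s^\pm_m$ by $(\lambda_v/\lambda_{v'})^{\pm1}$.

The \emph{cell} of a point of $\CT$ is $\{m\}$ for the fixed point $m$, the interval $[j-\frac12,j+\frac12]$ for any other point of $L_j$, and $\BR$ if $t\neq0$. The cell of a point of $\CT^E$ is the product of the cells of its coordinates. The point is \emph{stable} if $\phi$ lies in the image of its cell under $\partial$. The torus $K$ acts freely on the stable locus. Let
\[
Y_\Gamma=Y^\phi_\Gamma\to\BA^E
\]
be the quotient, and let $Y^0_\Gamma$ be its central fiber. The variety $Y_\Gamma$ is toric under $T_\Gamma=\BG_m^{2E}/K$ and flat over $\BA^E$. The rays of its fan do not depend on $\phi$. A separating edge only contributes a factor $\BA^1$. We put
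\[
S_\Gamma:=H^*(BT_\Gamma),\qquad R^\phi_\Gamma:=H^*_{T_\Gamma}(Y^\phi_\Gamma),
\]
and we add an index $e$ to the classes coming from the factor $e$. The ring $S_\Gamma$ is generated by the $\hbar_e$ and by the sums $\sum_e\gamma_eu_e$ with $\gamma\in H_1(\Gamma):=H_1(\Gamma,\BZ)$.

Let $\sG$ be the following category of stable graphs of type $(g,n)$. A morphism $\Gamma'\to\Gamma$ is an identification of $\Gamma'$ with an edge contraction of $\Gamma$, together with an element $\gamma\in H_1(\Gamma')$. It defines a map $\CT^{E'}\to\CT^E$. This map shifts the factor $e$ by $\gamma_e$, reflects it if the orientations disagree, and inserts the unit of the torus in the contracted factors. Morphisms are composed as these maps are. In this way $Y_\Gamma$ and $T_\Gamma$ are functors on $\sG$, and
\begin{equation}\label{eq:slice}
\{t_e\neq0\text{ for all }e\notin E'\}=T_\Gamma\times^{T_{\Gamma'}}Y_{\Gamma'}\subset Y_\Gamma.
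\end{equation}

\subsection{Uniformization}\label{sec:unif}
Let $C$ be a stable curve with dual graph $\Gamma$, and put $g'=g-b_1(\Gamma)$. Let $\Delta\to B$ be a polydisc of plumbing coordinates centered at $C$. Each curve over $\Delta$ is obtained from a deformation $\widetilde C$ of the normalization of $C$ by inserting necks $\{w_0w_1=t_e\}$. Here $w_0$ is the coordinate at the tail of $e$.

Choose a holomorphic family of line bundles on the curves $\widetilde C$, with $\chi=0$ on each component, parameterized by the universal cover $\BC^{g'}$ of the Jacobian. Trivialize it near the preimages of the nodes. Over the chart $m$ of $\CT$, consider the sheaf on the neck with generators $f_0,f_1$ and relations
\[
w_1f_0=s^-_mf_1,\qquad w_0f_1=s^+_mf_0.
\]
Glue it to the line bundle by setting $f_0=w_0^m$ and $f_1=w_1^{-m}$ on the two collars. This produces a $K$-equivariant family of sheaves over $\BC^{g'}\times\Delta\times_{\BC^E}\CT^E$, taken up to scalars, which does not depend on $\phi$. At a fixed point $\bfm\in\BZ^E$ the sheaf is $\bigoplus_v\CF_v$ with $\chi(\CF_v)=(\partial\bfm)_v$. The two notions of stability agree.

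We also need the Artin fan $\CA$ of the tropical universal Jacobian. Its cones are indexed by stable graphs with a set of nonfree nodes and a $\phi$-stable multidegree. There is a smooth surjective tropicalization map $X\to\CA$ \cite{MMUV}.

\begin{prop}[{\cite{OS,Mum,MW,MMUV}}]\label{prop:unif}
For $\Delta$ small enough, the following hold.
\begin{enumerate}
\item[(i)] The classifying map
\[
U:=\BC^{g'}\times\Delta\times_{\BC^E}Y_\Gamma\to X_\Delta
\]
is a universal covering. Its deck group is free abelian of finite rank and permutes the toric strata through its quotient $H_1(\Gamma)$.
\item[(ii)] The map $U\to\CA$ factors through an \'etale map $[Y_\Gamma/T_\Gamma]\to\CA$, compatibly with the morphisms of $\sG$. The stack $[Y^0_\Gamma/T_\Gamma]$ is a Galois covering, with group $\Aut_\sG(\Gamma)$, of the stratum of $\CA$ with stable graph $\Gamma$.
\end{enumerate}
\end{prop}

Over the center of $\Delta$, part (i) is the description of the compactified Jacobian by Oda--Seshadri. In the family it is Mumford's uniformization, or that of the logarithmic Jacobian. Part (ii) says that stable cells modulo $H_1(\Gamma)$ correspond to sets of nonfree nodes with a stable multidegree.

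\begin{lem}\label{lem:degree}
Let $N\in\BV$, and choose $\mu\in\BZ^E$ such that $\partial\mu$ is the multidegree of $N$. On compact curves in $Y_\Gamma$ we have numerical equivalences
\[
\Theta\equiv\sum_eD_{e,2},\qquad\xi_N\equiv-\sum_e\mu_eu_e.
\]
\end{lem}

\begin{proof}
By \eqref{eq:slice} we may work on the central fiber. There all four classes descend from $K$-equivariant classes on a product of chains. Such a class is determined by its degrees on the $L_j$ and its restriction to $\bfm=0$.

Along $L_j$ the family is the kernel of a surjection from a fixed sheaf onto $\CO_{\BP^1}(1)$ placed at the node. So $\Theta$ has degree $1$ and $\xi_N$ has degree $0$. At $\bfm=0$, let $\eta_v$ be the weight of $\CF_v$. The relations on the neck give $u_e=\eta_v-\eta_{v'}$ for an edge from $v$ to $v'$. The weight of $\Theta$ is $0$, and that of $\xi_N$ is $\sum_v\eta_v\deg_vN=-\sum_e\mu_eu_e$. Now compare with \eqref{eq:restrict}.
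\end{proof}

In particular, $\Theta+\xi_\phi$ is the polarization defining the quotient $Y_\Gamma^\phi$. Its degree on an invariant curve is the length of the corresponding edge of the periodic tiling of $\partial^{-1}(\phi)$ by cells. Hence connected curves of bounded order through a given point stay in a bounded part of $Y_\Gamma$.

Finally, consider the rational self-map of $X$ given by
\[
[3]:\CL\mapsto\CL^3\otimes\omega^{-1}.
\]
On a smooth neck, the two trivializations of $\CL$ differ by $s_0^-/w_1$, and those of $\omega$ differ by $-t/w_1^2$. So $[3]$ lifts to a rational self-map of $U$ which sends $s_0^-$ to $(s_0^-)^3/t$ up to a unit. In other words, up to units the lift is the toric map
\begin{equation}\label{eq:three}
(1,j)\mapsto(1,3j).
\end{equation}
Its pullback on $S_\Gamma$ is multiplication by $3^{\mathrm{wt}}$.

\section{Quantum cohomology of the toric models}\label{sec:local}

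In this section we fix $\Gamma$ and prove the equivariant analogue of Theorem \ref{thm:main} for $Y_\Gamma$; see Theorem \ref{thm:local}. Formula \eqref{eq:GW} defines $S_\Gamma$-multilinear operations on $R^\phi_\Gamma$, with $Q^\beta$ computed by Lemma \ref{lem:degree}, because $\ev_0$ is proper. These operations commute with the morphisms of $\sG$.

\subsection{A module independent of stability}
We call $I\subset E$ \emph{nonseparating} if $\Gamma\setminus I$ is connected. Let $W_\Gamma\subset A^{\otimes E}$ be the $S_\Gamma$-submodule spanned by the \emph{standard monomials}
\[
\prod_{e\in I}D_{e,k_e},\qquad I\text{ nonseparating},\quad k_e\geq1.
\]
It is graded by the weight and does not depend on $\phi$. It is a contravariant functor on $\sG$, with the classes of contracted edges restricting to zero.

\begin{lem}\label{lem:window}
Restriction to the stable locus is an injection $W_\Gamma\to R^\phi_\Gamma$.
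\end{lem}

\begin{proof}
We may assume that $\phi$ is rational. We use the Kirwan stratification \cite{Kir} of $\CT^E$. The stratum of a point is indexed by the point of $\partial(\text{cell})$ nearest to $\phi$. By periodicity, only finitely many indices lie within a given distance of $\phi$. So we can add the unstable strata one at a time, as in the case of finite type.

Suppose that $w\in W_\Gamma$ vanishes on the open set obtained so far. The next stratum is an affine bundle over an open subset $Z$ of the fixed locus of a cocharacter $\lambda\neq0$ of $K$. Let $E_\lambda$ be the set of edges on whose factor $\lambda$ acts nontrivially. Its removal disconnects $\Gamma$.

The equivariant cohomology of $Z$ is a polynomial ring in the parameter of $\lambda$. The Euler class of the normal bundle of the stratum has degree $|E_\lambda|$ in this parameter, with invertible leading coefficient. Elements of $S_\Gamma$ have degree $0$, and a standard monomial has degree at most $|I\cap E_\lambda|<|E_\lambda|$. On the enlarged open set, $w$ is pushed forward from a class $w'$ on the stratum. So $w|_Z$ is the Euler class times $w'|_Z$, and the degree bound forces $w'=0$.

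Thus an element vanishing on the stable locus vanishes at every fixed point of $\CT^E$, and hence is zero.
\end{proof}

\subsection{Toric relations}
By a \emph{generator} we mean a class $D_{e,k}$ with $k\geq1$ and $e$ a nonseparating edge. Take finitely many formal variables $\epsilon_{e,k}$ of weight $-k$. Let $\star$ be the big quantum product at the point $\epsilon=\sum\epsilon_{e,k}D_{e,k}$.

For a curve class $\beta$, put $d_{e,m}=\rho^+_{e,m}\cdot\beta$. Then $D_e(x)\cdot\beta=\sum_md_{e,m}e^{mx}$. By the divisor equation, $\star$ is obtained from the small product by replacing $Q^\beta$ with
\[
Q^\beta\exp\Big(\sum_{e,m}d_{e,m}\epsilon_e(m)\Big),\qquad\epsilon_e(m):=\sum_k\epsilon_{e,k}\frac{m^{k-1}}{(k-1)!}.
\]
At a given fixed point and up to a given order, only finitely many quantum monomials of a given length in the $L_{e,j}$ are nonzero. We may therefore evaluate infinite sums of such monomials using $\star$.

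\begin{lem}\label{lem:nocorr}
A standard monomial equals the quantum product of its factors.
\end{lem}

\begin{proof}
The class $D_{e,k}$ is supported on $\{t_e=0\}$, and $t_e$ is constant on connected compact curves. So each coefficient of the difference of the two products is a class of degree $2|I|$ supported on $\{t_e=0,\ e\in I\}$. By flatness this locus has pure codimension $|I|$. The coefficient is thus a combination of its irreducible components, all of which meet the open set \eqref{eq:slice} with $E'=I$.

Since $I$ is nonseparating, $\Gamma'$ has one vertex and $Y_{\Gamma'}=\CT^I$. There the classes of the components are linearly independent, also for infinite sums. The difference vanishes on $\CT^I$ by the K\"unneth formula for quantum products.
\end{proof}

A \emph{bond} is a minimal separating set $b\subset E$. It consists of the edges between a connected subcurve $Z$ and its connected complement. We only consider bonds with $|b|\geq2$. We orient their edges towards $Z$ and write $\alpha_b=\deg_Z$ for the root. For $\bfm\in\BZ^b$ let $|\bfm|=\sum_em_e$.

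\begin{lem}\label{lem:circuit}
For a nonseparating edge $e$ and $m<m'$, we have
\begin{equation}\label{eq:circ1}
\rho^-_{e,m}\star\rho^+_{e,m'}=q^{m'-m}e^{\epsilon_e(m')-\epsilon_e(m)}\,\rho^+_{e,m}\star\rho^-_{e,m'}.
\end{equation}
For a bond $b$ and $\bfm\in\BZ^b$, we have the following identity of quantum products:
\begin{equation}\label{eq:circ2}
\prod_{e\in b}\rho^+_{e,m_e}=q^{|\bfm|}e^{\alpha_b(z)+\sum_e\epsilon_e(m_e)}\prod_{e\in b}(-\rho^-_{e,m_e}).
\end{equation}
\end{lem}

\begin{proof}
We may contract the separating edges. Let $\CT_\ell\subset\CT$ be the union of the charts with $|m|\leq\ell$. It is a GIT quotient by a torus of the variety
\[
\{(\sigma^+_m,\sigma^-_m)_{|m|\leq\ell}:\ \sigma^+_m\sigma^-_m\text{ is independent of }m\},
\]
and $\rho_m^\pm=\{\sigma^\pm_m=0\}$. Let $Y_\ell$ be the GIT quotient of $\CT_\ell^E$ by $K$ for the polarization $\Theta+\xi_\phi$. It is cut out transversally by regular functions in a nonsingular semiprojective toric variety $Y'_\ell$ with homogeneous coordinates $\sigma^\pm_{e,m}$. This is a Lawrence toric variety \cite{HS}.

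The curve classes of $Y'_\ell$ are the vectors $d=(d_{e,m})$ for which $(\sum_md_{e,m})_e$ is a coboundary. The divisor $\{\sigma^\pm_{e,m}=0\}$ has degree $\pm d_{e,m}$. In Givental's equivariant $I$-function, each nonzero entry of $d$ contributes a factor vanishing to first order at infinity in the loop variable. A nonzero $d$ has at least two nonzero entries, since no edge is separating. So the mirror map is trivial, and the mirror theorem \cite{Giv,CCIT} gives the Batyrev relations
\[
\prod_{d_i>0}(\rho_i^+)^{d_i}\prod_{d_i<0}(\rho_i^-)^{-d_i}=\mathsf Q^d\prod_{d_i>0}(\rho_i^-)^{d_i}\prod_{d_i<0}(\rho_i^+)^{-d_i}.
\]
Here $i=(e,m)$, the products are quantum products, and $\mathsf Q^d$ is the Novikov variable. Regular functions are constant on connected compact curves, so restriction to $Y_\ell$ preserves quantum products. Any bounded part of $Y^0_\Gamma$ has a neighborhood in common with $Y_\ell$ for $\ell\gg0$. Hence the relations hold on $Y_\Gamma$, at every fixed point and to every order.

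Taking $d_{e,m'}=1$ and $d_{e,m}=-1$ gives \eqref{eq:circ1}. For \eqref{eq:circ2} take $d_{e,m_e}=1$ for $e\in b$. By Lemma \ref{lem:degree} this class has $\Theta\cdot\beta=|\bfm|$ and $\xi_N\cdot\beta=-\alpha_b(N)$. The sign comes from $\alpha_b(\kappa)\equiv|b|\bmod2$.
\end{proof}

\subsection{Fay identities}
We now sum these relations over all indices. We give the variables $x,y,x_e$ weight $-1$. Then $D_e(x)$ and $F(x,\alpha(z))$ are homogeneous of weight $1$, and so is
\begin{equation}\label{eq:F1}
F_1(x)=\sfc(x)-\sum_{d\geq1}\frac{q^d}{1-q^d}\varsigma(2dx)=\frac1x-2\sum_{k\geq2\text{ even}}G_k\frac{x^{k-1}}{(k-1)!}.
\end{equation}
Expressions in several variables are expanded as iterated Laurent series, in any fixed order.

\begin{prop}\label{prop:bond}
For a bond $b$, we have the following identity of quantum products, evaluated at $\zeta=\alpha_b(z)$:
\begin{equation}\label{eq:bond}
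\prod_{e\in b}D_e(x_e)=\exp\Big(\sum_{e\in b}\epsilon_e(\partial_{x_e})\partial_\zeta\Big)\sum_{e\in b}\hbar_eF(x_e,\zeta)\prod_{e'\in b\setminus e}D_{e'}(x_{e'}-x_e).
\end{equation}
The right-hand side has coefficients in $\QJ[[\epsilon]]$ and is homogeneous of weight $|b|$.
\end{prop}

\begin{proof}
Write $\Pi_e=\hbar_e\prod_{e'\neq e}D_{e'}(x_{e'}-x_e)$ and $\rho^\pm_\bfm=\prod_e(\pm\rho^\pm_{e,m_e})$. For every integer $m_0$, we claim the following identity of formal expressions in the $L_{e,j}$:
\begin{equation}\label{eq:brion}
\prod_eD_e(x_e)=\sum_e\frac{e^{m_0x_e}}{1-e^{-x_e}}\Pi_e+\sum_{|\bfm|>m_0}e^{\bfm\cdot\bfx}\rho^+_\bfm+\sum_{|\bfm|\leq m_0}e^{\bfm\cdot\bfx}\rho^-_\bfm.
\end{equation}
To compare the coefficients of $\prod_eL_{e,j_e}$, apply the residue theorem on $\BC/2\pi i\BZ$ to
\[
\frac{e^{m_0y}}{1-e^{-y}}\prod_e\frac{e^{j_e(x_e-y)}}{\varsigma(x_e-y)}\,dy.
\]
The pole $y=0$ gives the left-hand side, and the poles $y=x_e$ give the first sum. The ends $\mathrm{Re}\,y\to-\infty$ and $\mathrm{Re}\,y\to+\infty$ give the second and third sums. This is Brion's formula for a simplex.

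Subtracting \eqref{eq:brion} for two consecutive values of $m_0$, we get
\begin{equation}\label{eq:wall}
\sum_{|\bfm|=m}e^{\bfm\cdot\bfx}(\rho_\bfm^+-\rho_\bfm^-)=\sum_ee^{mx_e}\Pi_e.
\end{equation}
Now evaluate with $\star$ and take $m_0=\lfloor\alpha_b(\phi)\rfloor$. If $Q$ denotes the scalar in \eqref{eq:circ2}, then
\[
\rho_\bfm^+=\frac{Q}{Q-1}(\rho_\bfm^+-\rho_\bfm^-),\qquad\rho_\bfm^-=\frac{1}{Q-1}(\rho_\bfm^+-\rho_\bfm^-).
\]
Substitute these in \eqref{eq:brion}. The variables $\epsilon$ enter $Q$ by shifting $\zeta$ by $\sum_e\epsilon_e(m_e)$. On the term $e^{\bfm\cdot\bfx}$, this shift is the exponential operator in \eqref{eq:bond}. After extracting that operator, \eqref{eq:wall} and \eqref{eq:Kron} give the result.
\end{proof}

\begin{prop}\label{prop:edge}
Fix a nonseparating edge, omit its index, and put $v=x+y$. Then
\begin{equation}\label{eq:edge}
D(x)\star D(y)-u\star D(v)=\hbar\Big(\big(F_1(x)+F_1(y)-F_1(v)\big)D(v)-D'(v)+\mathcal E\Big).
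\end{equation}
Here $\mathcal E$ is linear in the $D_k$, has coefficients in $\QJ[[\epsilon]]$, vanishes for $\epsilon=0$, and does not depend on $\phi$. The right-hand side is homogeneous of weight $2$.
\end{prop}

\begin{proof}
We first show that, as formal quadratic expressions in the $L_j$,
\begin{multline}\label{eq:quad}
D(x)D(y)-uD(v)-\hbar\big((\sfc(x)+\sfc(y)-\sfc(v))D(v)-D'(v)\big)\\
=\sum_{m<m'}(e^{m'x}-e^{mx})(e^{m'y}-e^{my})\rho^-_m\rho^+_{m'}.
\end{multline}
The left-hand side vanishes at every fixed point of $\CT$. This follows from \eqref{eq:restrict} and the identities $\sfc'=\frac14-\sfc^2$ and $(\sfc(x)+\sfc(y))\sfc(v)=\sfc(x)\sfc(y)+\frac14$. So it is a combination of the $L_jL_{j'}$ with $j'-j\geq2$, or equivalently of the $\rho_m^-\rho_{m'}^+$ with $m<m'$. To read off the coefficients, specialize $\rho_m^+=-\rho_m^-=d_m$ for an arbitrary finitely supported sequence $(d_m)$. Then $\hbar=0$ and $D(x)=\sum_md_me^{mx}$, and \eqref{eq:quad} follows.

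If $Q$ denotes the scalar in \eqref{eq:circ1}, that relation reads
\[
\rho^-_m\star\rho^+_{m'}=\frac{Q}{1-Q}\,\hbar(\rho^+_m-\rho^+_{m'}).
\]
Put $d=m'-m$. We have $\sum_me^{(m+d/2)v}(\rho^+_m-\rho^+_{m+d})=\varsigma(dv)D(v)$. So the right-hand side of \eqref{eq:quad} evaluates to
\[
\hbar\sum_{d,l\geq1}q^{dl}\,\varsigma(dx)\varsigma(dy)\,e^{l\delta_d}\big[\varsigma(dv)D(v)\big],\qquad\delta_d:=\epsilon(\partial_v+\tfrac d2)-\epsilon(\partial_v-\tfrac d2).
\]
Expand $e^{l\delta_d}$. Since $\varsigma(x)\varsigma(y)\varsigma(v)=\varsigma(2v)-\varsigma(2x)-\varsigma(2y)$, formula \eqref{eq:F1} shows that the term without $\delta_d$ replaces $\sfc$ by $F_1$. Let $\hbar\mathcal E$ be the sum of the other terms.

Consider the term containing $\delta_d^a$ with $a\geq1$. As $\varsigma$ and $\delta_d$ are odd in $d$, it involves only powers $d^i$ with $i-a$ odd and at least $3$. If $d$ is given weight $1$, then $\varsigma(dx)\varsigma(dy)\delta_d^a[\varsigma(dv)D(v)]$ has weight $1-a$. The summation replaces $d^i$ by
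\[
\sum_{d,l}d^il^aq^{dl}=(q\partial_q)^aG_{i-a+1},
\]
which is a quasimodular form of weight $i+a+1$. The total weight is therefore $2$.
\end{proof}

For $\epsilon=0$, equations \eqref{eq:bond} and \eqref{eq:edge} are the Fay identities satisfied by the functions $\hbar_eF(x,\zeta_e)$ when $\sum_{e\in b}\zeta_e=\alpha_b(z)$; compare \cite{BL}.

\subsection{The local theorem}

\begin{thm}\label{thm:local}
For $r\geq2$ there are $S_\Gamma$-multilinear maps
\[
\sfm_r:W_\Gamma^{\otimes r}\to W_\Gamma\otimes\QJ
\]
which preserve the total weight, and whose $\phi$-expansions are the equivariant Gromov--Witten series of $Y^\phi_\Gamma$ for all $\phi$. They commute with the morphisms of $\sG$.
\end{thm}

\begin{proof}
We claim that a quantum monomial in the generators equals an element of $(W_\Gamma\otimes\QJ)[[\epsilon]]$ of the same weight, which is independent of $\phi$. Let $I$ be the set of edges occurring in the monomial. We use induction on the number of factors, and then descending induction on $|I|$.

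If $I$ contains a bond, a coefficient of \eqref{eq:bond} lowers the number of factors. Suppose that $I$ is nonseparating. If no edge is repeated, we apply Lemma \ref{lem:nocorr}. Otherwise the monomial contains some $D_{e,k}\star D_{e,l}$. Up to terms with fewer factors, \eqref{eq:edge} replaces it by a multiple of $u_e\star D_{e,k+l-1}$. There is a cycle through $e$ whose other edges lie outside $I$. It expresses $u_e$ as an element of $S_\Gamma$ of weight $1$ plus a combination of classes $u_{e'}$ with $e'\notin I$. Each resulting monomial has fewer factors or a larger set of edges. Every step is homogeneous and independent of $\phi$, so the claim follows.

By Lemma \ref{lem:nocorr}, the claim applies to the product of two standard monomials. Extracting coefficients in $\epsilon$ proves the assertion on $\sfm_r(a_1,\dots,a_r)$ when all but two of the $a_i$ are generators.

In general we may assume that the $a_i$ are standard monomials different from $1$, and that at least three of them are not generators. Say that $a_1$ and $a_2$ are among these. Let $\circ$ be the small quantum product, and write $a_1=a\circ D$ with $D$ a generator. Put $\mathbf a=(a_3,\dots,a_r)$. The WDVV equation gives
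\[
m_r(a\circ D,a_2,\mathbf a)=m_r(a,a_2,\mathbf a)\circ D+m_r(a\circ a_2,D,\mathbf a)-m_r(a,D,\mathbf a)\circ a_2+\cdots,
\]
where the omitted terms are compositions of operations with fewer than $r$ inputs. We conclude by induction on $r$, then on the number of inputs which are not generators, and then on the length of $a_1$.

The maps $\sfm_r$ are well defined, multilinear, and natural because their expansions are. Here we use Lemma \ref{lem:window} and the injectivity of the $\phi$-expansion.
\end{proof}

The module $W_\Gamma$ is much smaller than $R^\phi_\Gamma$. The next result shows that the difference disappears on passing to the quotient by the deck group.

\begin{prop}\label{prop:unip}
The $S_\Gamma$-modules $W_\Gamma$ and $R^\phi_\Gamma$ are free. If $\Lambda$ is a free abelian group of finite rank surjecting onto $H_1(\Gamma)$, then
\[
W_\Gamma\otimes_{S_\Gamma}\BQ\to R_\Gamma^\phi\otimes_{S_\Gamma}\BQ=H^*(Y_\Gamma)
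\]
induces an isomorphism on the group cohomology of $\Lambda$.
\end{prop}

\begin{proof}
Consider the union of the strata of $Y_\Gamma^0$ whose cells lie in $[-\ell,\ell]^E$. It is compact. For a generic linear function on $\partial^{-1}(\phi)$, each vertex of the corresponding finite tiling is the minimum of a unique maximal face. So this union is paved by affine spaces. Hence $Y_\Gamma$, which retracts to $Y^0_\Gamma$, has only even cohomology, and $R^\phi_\Gamma$ is free.

In each degree, $H_1(\Gamma)$ permutes the monomials in the toric divisors with finitely many orbits. So each graded piece of $R^\phi_\Gamma$ is the dual of a finitely generated $\BQ[\Lambda]$-module. Its locally unipotent part consists of the classes whose coefficients are polynomial on each orbit.

We claim that this part is $W_\Gamma$. Shifts act locally unipotently on $A$, which gives one inclusion. Taking constant terms in Theorem \ref{thm:local} shows that $W_\Gamma$ is a subring of $R^\phi_\Gamma$. It contains every $D_{e,k}$, since for a separating edge these classes are multiples of $\hbar_e$. So it contains the image of $A^{\otimes E}$. In particular it contains
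\[
\sum_{\bfj}P(\bfj)\prod_{e\in E'}L_{e,j_e}^{a_e}L_{e,j_e+1}^{b_e}
\]
for every $E'\subset E$, all $a_e\geq1$ and $b_e\geq0$, and every polynomial $P$. The nonzero monomials in this sum form finitely many orbits, distinguished by the value of $\partial\bfj$ on $\Gamma'$. We can prescribe $P$ to be any polynomial on one orbit and zero on the others. This proves the claim.

For a finitely generated $\BQ[\Lambda]$-module $M$, the locally unipotent part of $M^*$ is $\Hom_\Lambda(M,\mathrm{Pol})$. Here $\mathrm{Pol}$ is the module of polynomial functions on $\Lambda$, which is the injective hull of the trivial module. This functor of $M$ is exact, and its group cohomology is $H_*(\Lambda,M)^*=H^*(\Lambda,M^*)$. Apply the exactness to the Koszul complex of the free $S_\Gamma$-module $R^\phi_\Gamma$. We find that $W_\Gamma$ has no higher Tor with $\BQ$, so it is free. We also find that $W_\Gamma\otimes_{S_\Gamma}\BQ$ is the locally unipotent part of $H^*(Y_\Gamma)$, which gives the last assertion.
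\end{proof}

\section{From local to global}\label{sec:global}

In this section we glue the operations of Theorem \ref{thm:local} and prove Theorem \ref{thm:main}. Gluing requires cochains. So complexes, functors, and limits are understood in the derived $\infty$-category $D(\BQ)$, and $C^*$ denotes rational cochains.

\subsection{Charts}
A \emph{chart} is a manifold $U=\Omega\times_{\BC^E}Y_\Gamma$, where $\Omega$ is a product of discs and copies of $\BC$, and $\Omega\to\BC^E$ is a coordinate projection. The map $U\to Y_\Gamma$ is a homotopy equivalence, as one checks on the affine toric open sets. In particular $U$ is simply connected.

Let $\sC$ be the category of charts and holomorphic maps over $\CA$. Let $\sC_\infty$ be its localization at the projections $U\times\BC\to U$. As usual, its mapping spaces are the simplicial sets $\Hom_\sC(U\times\BC^\bullet,U')$, where $\BC^\bullet$ is the algebraic simplex. The functor $C^*$ descends to $\sC_\infty$. Let $\sO\subset\sC_\infty$ be the full subcategory on the varieties $Y_\Gamma$.

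\begin{lem}\label{lem:charts}
If $U$ is a chart with graph $\Gamma'$, then
\[
\Map(U,Y_\Gamma)\simeq T_\Gamma\times\Hom_\sG(\Gamma',\Gamma).
\]
Consequently the inclusion of $\sO$ has a left adjoint $\tor:\sC_\infty\to\sO$, whose unit is the projection $U\to Y_{\Gamma'}$.
\end{lem}

\begin{proof}
We first lift $U\to\CA$ to $[Y_\Gamma/T_\Gamma]$. The central fiber of $U$ is simply connected. By Proposition \ref{prop:unif}(ii) and \eqref{eq:slice}, the lifts over it are indexed by $\Hom_\sG(\Gamma',\Gamma)$. Each extends to $U$ through $Y_{\Gamma'}\to Y_\Gamma$. The extension is unique, because every toric stratum of $U$ is connected and its closure meets the central fiber.

The further lifts to $Y_\Gamma$ are the holomorphic maps $U\to T_\Gamma$. The same discussion applies to $U\times\BC^k$. The simplicial group $\CO(U\times\BC^\bullet)$ is contractible, so the exponential sequence gives $\CO^*(U\times\BC^\bullet)\simeq K(\BZ,1)$. This proves the formula. It shows that $U\to Y_{\Gamma'}$ induces an equivalence on maps to any $Y_\Gamma$.
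\end{proof}

Thus $\sO$ is the category of pairs consisting of $\Gamma\in\sG$ and a point of $BT_\Gamma$. It does not depend on $\phi$. The point of $BT_\Gamma$ underlying $\tor(U)$ has the following description. The map $U\to[Y_\Gamma/T_\Gamma]\to BT_\Gamma$ is null-homotopic. Since $H^1(U,\BZ)=0$, the component of null-homotopic maps in $\Map(U,BT_\Gamma)$ is $BT_\Gamma$ itself. This point is unchanged if a closed analytic subset of codimension at least $2$ is removed from $U$.

\subsection{The realization functor}
A \emph{module} $M$ is a contravariant functor on $\sG$ whose values $M_\Gamma$ are bounded below graded $S_\Gamma$-modules, with semilinear transition maps. The grading here is the cohomological one. Examples are $R^\phi$, $W$, and the tensor powers of $W$ over $S$.

For a torus $T$, the commutative algebra $C^*(BT)$ is free on $H^2(BT)[-2]$, naturally in $T$. So a point of $BT_\Gamma$ gives an augmentation of $S_\Gamma$, and a module $M$ defines a functor
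\[
\Psi(M):\sO^{\mathrm{op}}\to D(\BQ),\qquad Y_\Gamma\mapsto M_\Gamma\otimes^L_{S_\Gamma}\BQ.
\]
The construction $\Psi$ is symmetric monoidal.

The Borel construction of $Y_\Gamma$ is the homotopy colimit of the spaces $BT_\sigma$ over the cones $\sigma$ of the fan, where $T_\sigma$ is the stabilizer of the orbit of $\sigma$. So its cochain algebra is the homotopy limit of the $H^*(BT_\sigma)$. For a nonsingular fan this agrees with the ordinary limit $R_\Gamma^\phi$. The Eilenberg--Moore theorem then gives an equivalence of functors on $\sO$,
\begin{equation}\label{eq:EM}
\Psi(R^\phi)\simeq C^*.
\end{equation}

Let $\sI$ be the category of the pairs $(\Delta,U)$ of Proposition \ref{prop:unif}, with morphisms the commutative squares over $X\to B$. It maps to $\sC$. The polydiscs $\Delta$ form a basis of the \'etale topology of the analytic stack $B$. We define $\Phi(M)$ to be the complex of sheaves on $B$ associated with
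\[
\Delta\mapsto R\Gamma\big(\pi_1(X_\Delta),\Psi(M)(\tor\,U)\big).
\]
The functor $\Phi$ is lax symmetric monoidal. It commutes with direct sums of uniformly bounded below modules. So does $H^*(B,\Phi(-))$, since $B$ is compact.

We call a module \emph{weighted} if it has a second grading extending the weight on $S$, with two properties. Contractions and graph isomorphisms preserve the weight, and each $\gamma\in H_1(\Gamma)$ acts as the exponential of a locally nilpotent operator of weight $-1$. The modules $W^{\otimes r}$ and $W\otimes\QJ$ are weighted.

\begin{prop}\label{prop:Phi}
\begin{enumerate}
\item[(i)] The functor $\Phi$ does not depend on $\phi$.
\item[(ii)] There are canonical equivalences $\Phi(W)\simeq\Phi(R^\phi)\simeq R\pi_*\BQ_X$.
\item[(iii)] For a weighted module $M$, the operator $3^{\mathrm{wt}}$ induces an endomorphism $\nu$ of $\Phi(M)$, natural in $M$ and compatible with tensor products. For $M=W$, it restricts to $[3]^*$ over $\mathcal M_{g,n}$.
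\end{enumerate}
\end{prop}

\begin{proof}
For different $\phi$, the manifolds $U$ are isomorphic in codimension $1$, compatibly with their maps to the Jacobian and with the labels of their toric divisors. This identifies the categories $\sI$. The functor $\sI\to\sG$ only records the effect of a morphism on the graph and on these labels. The $T_\Gamma$-torsor on $U$ is given by line bundles of toric divisors. So the description after Lemma \ref{lem:charts} identifies the functors $\sI\to\sO$ as well. This proves (i).

The first equivalence in (ii) is Proposition \ref{prop:unip}. The second follows from \eqref{eq:EM} and $C^*(X_\Delta)=R\Gamma(\pi_1(X_\Delta),C^*(U))$.

For (iii) we use the lifts \eqref{eq:three} of $[3]$. Given a morphism $f$ of $\sI$, there is a unique morphism $\theta(f)$ over the same map of polydiscs with $\theta(f)\circ[3]=[3]\circ f$. This defines an endofunctor $\theta$ of $\sI$. It covers the endofunctor of $\sG$ which multiplies every $\gamma$ by $3$.

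The lift of $[3]$ is defined in codimension $1$ and pulls back toric divisors by the toric map \eqref{eq:three}. So the induced homomorphism $T_\Gamma\to T_\Gamma$ carries the point of $BT_\Gamma$ attached to $U$ to the one attached to $\theta(U)$, naturally on $\sI$. The operator $3^{\mathrm{wt}}$ is semilinear for this homomorphism, and it satisfies $\gamma\circ3^{\mathrm{wt}}=3^{\mathrm{wt}}\circ(3\gamma)$. It therefore defines a natural transformation
\[
\Psi(M)\circ\tor\circ\theta\to\Psi(M)\circ\tor
\]
on $\sI$. Composing with the pullback along $\theta$ on group cohomology gives $\nu$. Over $\mathcal M_{g,n}$ the graph has no edges and $W_\Gamma=\BQ$, so only this pullback remains.
\end{proof}

\subsection{Rigidity}
A natural transformation $f:\Psi(M)\to C^*$ on $\sO$ is in particular $T_\Gamma$-equivariant at $Y_\Gamma$. On homotopy fixed points it induces $S_\Gamma$-linear maps $f_\Gamma:M_\Gamma\to R^\phi_\Gamma$. The following is our local-to-global principle.

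\begin{prop}\label{prop:rigid}
Assume that each $M_\Gamma$ is free over $S_\Gamma$. If $f_\Gamma=0$ for all $\Gamma$, then $f$ is homotopic to zero.
\end{prop}

\begin{proof}
Let $\sO_s\subset\sO$ be the full subcategory of graphs with at most $s$ edges. Every morphism of $\sO$ is either invertible or increases the number of edges. So the fiber of the restriction map
\[
\RHom_{\sO_s}(\Psi(M),C^*)\to\RHom_{\sO_{s-1}}(\Psi(M),C^*)
\]
is the product, over the isomorphism classes of graphs with $s$ edges, of
\begin{equation}\label{eq:layer}
\RHom_{T_\Gamma\rtimes\Aut_\sG(\Gamma)}\big(\Psi(M)(Y_\Gamma),C^!_\Gamma\big).
\end{equation}
Here $C^!_\Gamma$ is the fiber of the map from $C^*(Y_\Gamma)$ to the limit of $C^*(Y_{\Gamma'})$ over all noninvertible morphisms $Y_{\Gamma'}\to Y_\Gamma$.

Group these morphisms according to the subset $E'\subsetneq E$. Those with a given $E'$ form the space $T_\Gamma/T_{\Gamma'}$, and the colimit of the $Y_{\Gamma'}$ over it is the open set \eqref{eq:slice}. These open sets cover $Y_\Gamma\setminus Y_\Gamma^0$ and are closed under intersection. Therefore
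\[
C^!_\Gamma=C^*(Y_\Gamma,Y_\Gamma\setminus Y^0_\Gamma).
\]
Let $R^!$ be its $T_\Gamma$-equivariant cohomology. It injects into $R^\phi_\Gamma$, since the equivariant cohomology of $Y_\Gamma\setminus Y^0_\Gamma$ is even.

We compute \eqref{eq:layer} in two steps. As $M_\Gamma$ is free, $\RHom_{T_\Gamma}$ has cohomology $\Hom_{S_\Gamma}(M_\Gamma,R^!)$. The orbit stratification gives a finite filtration of $R^!$. Its quotients are shifts of $\prod_\sigma H^*(BT_\sigma)$, where $\sigma$ runs over the orbits of a given dimension in $Y_\Gamma^0$. The group $H_1(\Gamma)$ permutes these orbits freely. Hence $\Hom_{S_\Gamma}(M_\Gamma,R^!)$ has a finite filtration by coinduced $H_1(\Gamma)$-modules, and it has no higher group cohomology. Since $H_1(\Gamma)$ has finite index in $\Aut_\sG(\Gamma)$, the cohomology of \eqref{eq:layer} is
\begin{equation}\label{eq:inj}
\Hom_{S_\Gamma}(M_\Gamma,R^!)^{\Aut_\sG(\Gamma)}\subset\Hom_{S_\Gamma}(M_\Gamma,R^\phi_\Gamma).
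\end{equation}

If $f$ is zero on $\sO_{s-1}$, then its restriction to $\sO_s$ comes from classes in \eqref{eq:layer}. Their images under \eqref{eq:inj} are the $f_\Gamma$, which vanish. So $f$ is zero on $\sO_s$. The number of edges is bounded, so the induction ends.
\end{proof}

\subsection{Rational curves and the Artin fan}
Fix $r$ and $\beta$, and let $m_{r,\beta}$ be the coefficient of $Q^\beta$ in \eqref{eq:GW}. To apply Proposition \ref{prop:rigid}, we need these operations to be natural on cochains.

\begin{lem}\label{lem:natural}
The operations $m_{r,\beta}$ come from a natural transformation
\[
(C^*)^{\otimes r}\to C^*[4-2r]
\]
on the category consisting of the charts and $X$, with maps over $\CA$. On the $T_\Gamma$-homotopy fixed points of $C^*(Y_\Gamma)$ it induces the equivariant operation of Section \ref{sec:local}.
\end{lem}

\begin{proof}
Let $Z$ be $X$ or one of the $Y_\Gamma$, and let $M_\beta(Z)$ be the derived moduli space of stable maps. In genus $0$ the absolute and the fiberwise spaces agree. Composition with $Z\to\CA$ maps $M_\beta(Z)$ to the derived Artin stack of maps from marked prestable curves to $\CA$.

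The relative tangent bundle of $Z\to\CA$ is the logarithmic tangent bundle of $Z$. It is trivial on $Y_\Gamma$. It is also trivial along any rational curve in a fiber of $\pi$, since such a curve lifts to a chart. So the map of moduli spaces is smooth. Let $\FM_\beta$ be the open image of $M_\beta(X)$. By Proposition \ref{prop:unif}, it is also the union of the images of the $M_\beta(Y_\Gamma)$. By Lemma \ref{lem:degree}, the class $\beta$ is determined by the map to $\CA$.

We claim that
\begin{equation}\label{eq:cart}
M_\beta(Z)\to\FM_\beta\times_{\ev_0,\CA}Z
\end{equation}
is an isomorphism. It is \'etale, because a trivial bundle on a genus $0$ curve, twisted down by one point, has no cohomology. So it suffices to show that a map $h$ in $\FM_\beta$ has a unique lift through any given lift of the marking $0$.

By lifting to a chart and using \eqref{eq:slice}, we may assume that this point lies in $Y^0_\Gamma$. The source of $h$ is simply connected, so $h$ lifts uniquely to the covering $[Y_\Gamma^0/T_\Gamma]$. The resulting $T_\Gamma$-torsor on the source is trivial. Indeed, this holds for one lift by the definition of $\FM_\beta$, and the covering is Galois. A trivial $T_\Gamma$-torsor on a connected compact curve has a unique section through each point. This proves the claim.

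It follows that $\ev_0:\FM_\beta\to\CA$ is proper, of Deligne--Mumford type, and quasi-smooth. Its virtual relative dimension is $r-2$, since $Y_\Gamma$ has trivial canonical bundle. A quasi-smooth morphism of derived Artin stacks has a relative fundamental class, which is compatible with base change and recovers the usual virtual class \cite{Khan}. Here it is a morphism
\[
R\ev_{0*}\BQ_{\FM_\beta}\to\BQ_\CA[4-2r]
\]
of complexes of sheaves on $\CA$. By base change, \eqref{eq:cart} also holds for every chart $Z$. Taking sections over $Z\to\CA$ gives maps $C^*(M_\beta(Z))\to C^*(Z)[4-2r]$ which are natural in $Z$. We precompose with the natural maps $\prod_i\ev_i^*$. The last assertion holds because $T_\Gamma$ acts on $Y_\Gamma$ over $\CA$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Set $\BH:=H^*(B,\Phi(W))$. By Proposition \ref{prop:Phi}, it is independent of $\phi$ and canonically isomorphic to each $H^*(\Jbar^\phi_{g,n})$. Applying $\Phi$ to the maps of Theorem \ref{thm:local}, we obtain
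\[
\Phi(W)^{\otimes r}\to\Phi(W^{\otimes r})\to\Phi(W\otimes\QJ)[4-2r].
\]
On cohomology these give $H^*(B)$-multilinear maps $\sfm_r:\BH^{\otimes r}\to\BH\otimes\QJ$, which are independent of $\phi$.

We first prove (i). By the support theorem of Migliorini--Shende--Viviani \cite{MSV}, as recalled in \cite[Section 2.4]{BMSY}, the perverse cohomology sheaves of $R\pi_*\BQ_X$ are the intermediate extensions of the local systems $R^k\pi_*\BQ$ on $\mathcal M_{g,n}$. The operator $\nu$ acts on the $k$-th local system by $3^k$, hence also on its intermediate extension. So $\nu$ acts on $\Gr^P_k\BH$ by $3^k$. It is therefore diagonalizable, and its eigenspaces $\BH_k$ split the perverse filtration.

For (iii), the local maps preserve the total weight, so the global maps $\sfm_r$ commute with $\nu$. On $\BH_k\otimes\QJ_w$ this operator is $3^{k+w}$. Comparing eigenvalues gives the assertion.

It remains to prove (ii). Fix $\phi$ and $\beta$. The coefficient of $Q^\beta$ in the $\phi$-expansion of the local maps $\sfm_r$ is a morphism of modules $\sfm_{r,\beta}:W^{\otimes r}\to R^\phi[4-2r]$. The transformation of Lemma \ref{lem:natural} descends to $\sC_\infty$, since its source and target do. Using \eqref{eq:EM}, we obtain two natural transformations
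\[
\Psi(W^{\otimes r})\to C^*[4-2r]
\]
on $\sO$. The first is $\Psi(\sfm_{r,\beta})$. The second is the restriction of $m_{r,\beta}$ along $\Psi(W)\to C^*$. They induce the same maps on equivariant cohomology by Theorem \ref{thm:local}. The module $W^{\otimes r}$ is free by Proposition \ref{prop:unip}, so they are homotopic by Proposition \ref{prop:rigid}.

The unit $U\to\tor(U)$ induces an equivalence on cochains. Hence the transformation $m_{r,\beta}$ on $\sC_\infty$ is pulled back along $\tor$ from its restriction to $\sO$. The homotopy therefore pulls back to $\sI$. Now take the cohomology of the deck groups, and then the cohomology of $B$. The first transformation gives the coefficient of $Q^\beta$ in $\sfm_r$. By the naturality for $U\to X$ in Lemma \ref{lem:natural}, the second gives the operation $m_{r,\beta}$ of $X$. This proves (ii). \qed

\subsection{Proofs of Corollaries \ref{cor:ring} and \ref{cor:poly}}
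The product $\sfm_2$ is associative, graded commutative, and unital, because its $\phi$-expansion is. The constant term of $m_2^\phi$ is the cup-product, which gives Corollary \ref{cor:ring}(i).

By Theorem \ref{thm:main}(iii), the component $\BH_k\otimes\BH_l\to\BH_{k+l-w}$ of the cup-product is obtained by applying $c_\phi$ to fixed elements of $\QJ_w$. It vanishes for $w<0$. For $w=0$ it is the product of $\Gr^P$, which gives Corollary \ref{cor:ring}(ii). For general $w$, formula \eqref{eq:const} gives Corollary \ref{cor:poly}. \qed

\begin{rmk}
Reducing the local products modulo $\QJ_{>0}$ makes $W$ a commutative algebra in modules. Hence $\Phi(W)$ is a sheaf of commutative differential graded algebras on $\Mbar_{g,n}$, independent of the stability condition, whose cohomology is the intrinsic ring. The map $\nu$ is an automorphism of this algebra, just as multiplication by $3$ is for an abelian scheme.
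\end{rmk}

\end{document}
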